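\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\un}{\underline n}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
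\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\triv}{triv}

\title{A density theorem for Hurwitz spaces and quantum shuffle algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $c$ be a union of conjugacy classes in a finite group $G$. The Hurwitz space with $n$ branch points is a cover of configuration space of degree $|c|^n$. We prove that its $i$-th Betti number is at most $|c|^{i+o(n)}$, an analogue of the Sarnak--Xue density hypothesis. For connected covers and a single class, the Betti numbers grow subexponentially along any stability line. Consequently, for each fixed $q$, the error in the count of $\F_q$-points is bounded up to a subexponential factor by just two terms: the size of one Frobenius eigenvalue on the stability line, and $|c|^nq^{n/2}$. We deduce Malle's predicted order of growth for geometrically connected $G$-extensions of $\F_q(t)$, for every $G$ and every $q>(|G|-1)^2$ prime to $|G|$, and the Cohen--Lenstra $H$-moment for $q>|H|^2$. Ma's weight filtration lowers the threshold further when many elements of $c$ commute. All of this follows from one theorem on the growth of $\Tor$ over graded Hopf algebras, proved by counting trivial constituents of braid group representations.
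\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation and background}
Let $G$ be a finite group and $c\subseteq G$ a nonempty union of conjugacy classes. The Hurwitz space $\Hur_n=\Hur_n^{G,c}$ parametrizes marked $G$-covers of the affine line with $n$ branch points and local monodromy in $c$. The connected covers form a union of components $\CHur_n$. Since the work of Ellenberg--Venkatesh--Westerland \cite{EVW16} and Ellenberg--Tran--Westerland \cite{ETW17}, extensions of $\F_q(t)$ have been counted through the formula
$$\#\CHur_n(\F_q)=\sum_i(-1)^i\operatorname{tr}\left(\mathrm{Frob}_q,H_c^{2n-i}(\CHur_{n,\overline\F_q},\overline\Q_\ell)\right).$$
Landesman--Levy \cite{LL24,LL25} computed the stable cohomology, which gives the main term. To control the rest of the sum one must know where the unstable cohomology begins, how large its Frobenius eigenvalues are, and how many eigenvalues there are.

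Ma has recently made progress on the first two points. In \cite{Ma26a} he describes the weights of the eigenvalues by a filtration on a quantum shuffle algebra. In \cite{Ma26b,Ma26c} he shows that finite computations give stability lines $i<\sigma n-O(1)$ whose slopes $\sigma$ approach the optimal one.

On the third point, the standard estimate is the cell count
\begin{equation}\label{eq:cells}
\dim H_i(\Hur_n,\Q)\le\binom{n-1}{i}|c|^n .
\end{equation}
Combined with a stability line of slope $\sigma$, it saves nothing unless $q>|c|^{2/\sigma}$. This is why the results above ask that $q$ be sufficiently large. Moreover, for fixed $q$ it never gives the error exponent $1-\sigma/2$ which the slope suggests. The bounds of \cite{Ma26c} accordingly hold up to a ``Betti number factor'', which becomes negligible only as $q\to\infty$.

\begin{question}\label{q:main}
How many Frobenius eigenvalues of a given size does a Hurwitz space have?
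\end{question}

We give three upper bounds, each valid for every finite group. Throughout, $\epsilon>0$ is arbitrary. Implied constants may depend on $G$, $c$, $\epsilon$, $\sigma$ and $q$, but never on $i$ or $n$. We write $\CHur_{\un}$ for the locus of connected covers with a prescribed number of branch points in each conjugacy class.

\begin{theorem}\label{thm:density}
For all $i$, $n$ and $\un$ we have
$$\dim H_i(\Hur_n,\Q)\ll(1+\epsilon)^n|c|^{i},\qquad \dim H_i(\CHur_{\un},\Q)\ll(|c|+\epsilon)^i .$$
\end{theorem}

Thus a Hurwitz cover of degree $N=|c|^n$ has $i$-th Betti number at most $N^{i/n+o(1)}$. The exponent interpolates linearly between degree zero and the middle degree, as in the density hypothesis of Sarnak--Xue \cite{SX91} for congruence covers. The base $|c|$ cannot be lowered in general. For $G$ abelian and $|c|\ge2$, the group $H_{n-1}(\Hur_n,\Q)$ is the degree $n$ part of a free graded Lie algebra \cite{Coh76}, and has dimension asymptotic to $|c|^n/n$.

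The second bound starts the interpolation at the stability line. We call $\sigma\in(0,1)$ a \emph{stability slope} if, after coning off finitely many stabilization maps, the homology of $\Hur_n$ vanishes for $i<\sigma n-O(1)$; see Definition \ref{def:slope}. For the non-splitting classes of \cite{EVW16} this is the usual notion. Every pair $(G,c)$ has a stability slope.

\begin{theorem}\label{thm:slope}
Let $c$ be a single conjugacy class generating $G$, and let $\sigma$ be a stability slope. Then for all $i\ge2$,
$$\dim H_i(\CHur_n,\Q)\ll(1+\epsilon)^n\,|c|^{\frac{i-\sigma n}{1-\sigma}} .$$
In particular, the Betti numbers in degrees $i=\sigma n+o(n)$ grow subexponentially.
\end{theorem}

The third bound sorts eigenvalues by weight instead of by degree. Let $\gamma$ be the growth rate of the associated graded of Ma's weight filtration, defined in Section \ref{sec:weights}. Let $\Delta$ be the largest number of elements of $c$ that fail to commute with one given element of $c$.

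\begin{theorem}\label{thm:weights}
In any characteristic prime to $|G|$, the number of Frobenius eigenvalues of weight $2n-u$ on $H_c^*(\Hur_n)$ is $\ll(1+\epsilon)^n\gamma^{u}$, uniformly in $u$. Moreover,
$$\gamma\le|c|\qquad\text{and}\qquad\gamma\le4\max\left(\Delta+1,\sqrt{|c|}\right).$$
\end{theorem}

\subsection{Counting function fields}
Let $q$ be prime to $|G|$, and suppose that $c$ is closed under $q$-th powers.

\begin{theorem}\label{thm:count}
Let $c$ be a single conjugacy class generating $G$, with stability slope $\sigma$. Let $X_n$ be $\CHur_n$ or $\CHur_n/G$, let $N_n$ be the number of its geometric components fixed by Frobenius, and write
$$\#X_n(\F_q)=N_n(q^n-q^{n-1})+E_n .$$
\begin{enumerate}[(a)]
\item For every $q$, we have $E_n\ll(1+\epsilon)^n\left(q^{(1-\sigma/2)n}+|c|^nq^{n/2}\right)$.
\item If $q>\gamma^2$, then $E_n\ll q^{(1-\eta)n}$ for some $\eta>0$.
\end{enumerate}
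\end{theorem}

Part (a) separates two quantities that \eqref{eq:cells} multiplies together. There is a power saving as soon as $q>|c|^2$, however small the slope. The exponent is $1-\sigma/2+\epsilon$ for every fixed $q\ge|c|^{2/(1-\sigma)}$, with no Betti number factor.

Part (b) bears out the suggestion in \cite{Ma26a} that weights should improve the homological method. For transpositions in $S_d$ we have $\Delta=2d-4$, so weights replace the condition $q>\binom d2^2$ by $q>64d^2$.

We record two applications. For a permutation $g\in S_d$, let $\ind(g)$ be $d$ minus its number of cycles.

\begin{corollary}\label{cor:malle}
Let $G\subseteq S_d$ be a nontrivial transitive group, and let $q>(|G|-1)^2$ be prime to $|G|$. Let $a$ be the least index of a nontrivial element of $G$, and let $b$ be the number of orbits of $q$-th powering on the conjugacy classes of index $a$. For large $X$, the number of geometrically connected $G$-extensions of $\F_q(t)$ whose associated degree $d$ extension has discriminant at most $X$ lies between two positive multiples of
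$$X^{1/a}(\log X)^{b-1}.$$
\end{corollary}

This is the order of growth predicted by Malle. For $q$ sufficiently large in terms of $G$ it is due to Landesman--Levy \cite{LL25}, and Santens \cite{San25} has found the leading constant in many cases. The range of $q$ is what is new.

\begin{corollary}\label{cor:CL}
Let $\ell$ be an odd prime and $H$ a finite abelian $\ell$-group of rank $r\ge1$. Let $q$ be odd with $q\not\equiv0,1\pmod\ell$. As $K$ runs over the fields $\F_q(t)(\sqrt f)$ with $f$ squarefree of odd degree $n$, the average of $\#\Surj(\Cl(\cO_K),H)$ is
$$1+O\left((1+\epsilon)^n\left(q^{-\frac n{4r+6}}+|H|^nq^{-n/2}\right)\right).$$
\end{corollary}

Here we use the slope $1/(2r+3)$ from \cite{Ma26c}. The table compares what the two Betti bounds extract from this same slope.

\begin{center}
\begin{tabular}{lcc}
\toprule
 & Cell count \eqref{eq:cells} & Theorem \ref{thm:slope}\\
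\midrule
The $H$-moment tends to $1$ & needs at least $q>|H|^{4r+6}$ & $q>|H|^2$\\
Error exponent $-\frac1{4r+6}+\epsilon$ for all $\epsilon$ & no fixed $q$ & $q\ge|H|^{2+\frac1{r+1}}$\\
\bottomrule
\end{tabular}
\end{center}

Our results bound secondary terms but do not compute them. We also sum absolute values of eigenvalues, so we do not reach a fixed $q$ with $G$ arbitrary.

\subsection{Growth of Tor}
The cohomology of $\Hur_n$ is $\Tor$ over a quantum shuffle algebra, and the theorems above come from a general statement about such Hopf algebras. We work over $k=\C$. Let $\Gamma$ be a finite group. Let $A=\bigoplus_{d\ge0}A_d$ be a connected graded Hopf algebra in Yetter--Drinfeld $\Gamma$-modules, with finite-dimensional components and finite growth rate
$$\gamma(A)=\max\left(1,\ \limsup_d\,(\dim A_d)^{1/d}\right).$$
Let $\Lambda=A\#k\Gamma$ be its bosonization.

\begin{theorem}\label{thm:tor}
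Let $N$ be a bounded complex of finite-dimensional graded $\Lambda$-modules. Suppose that there are constants $\kappa\ge1$ and $C_0$ such that $\Tor^A_{j,d}(k,N)=0$ whenever $d<\kappa j-C_0$. Then, uniformly in $j$ and $d$,
$$\dim\Tor^A_{j,d}(k,N)\ll(1+\epsilon)^d\,\gamma(A)^{\,d-\kappa j}.$$
\end{theorem}

So exponential growth can come only from the distance to the vanishing line. This is false for general graded algebras: a square-zero algebra on $r$ generators has $\gamma=1$ and $\dim\Tor_{j,j}=r^j$. A PBW basis would be a natural source of such bounds, but none is known for shuffle algebras over general nonabelian groups.

We use the braiding instead. Fix a large even integer $b$. We construct a Yetter--Drinfeld $\Lambda$-module $Y$, concentrated in degrees at least $\kappa b-O(1)$, such that $\Tor$ in homological degree about $mb$ is bounded by the number of trivial constituents of the braid group $B_m$ on $Y^{\otimes m}$. The module $Y$ is very large. However, up to shift it has only finitely many kinds of composition factor, and the list does not depend on $b$. The braid group acts on the multiplicity spaces through permutations, so these contribute only a polynomial in $m$. What remains is a loss of $B^m$, with $B$ independent of $b$. Per homological degree this is $B^{1/b}$, which tends to $1$.

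\subsection{Related work}
Polynomial growth of $\dim H_i(\Hur_n)$ in $n$ is proved in \cite{ETW17,BM24}. Those bounds, and the ones obtained by combining \eqref{eq:cells} with \cite{LL25}, do not determine the rate of growth in $i$.

The resolution of $k$ by Yetter--Drinfeld modules is as in Bichon \cite{Bic13}. The braid invariance we use is the mechanism behind braided commutativity of $\Ext$ \cite{MPSW10}. Playing symmetric group combinatorics against the merely exponential size of tensor powers is in the spirit of Etingof--Penneys \cite{EP24}. Lemma \ref{lem:simple} adapts the local composition series of Deodhar--Gabber--Kac \cite{DGK82}. The estimate for $\gamma$ uses heaps of pieces \cite{Vie86} and the convergence criterion of Koteck\'y--Preiss \cite{KP86}.

\section{Preliminaries}
\subsection{Hurwitz spaces}\label{sec:hurwitz}
Let $\Conf_n$ be the space of $n$ unordered distinct points of $\C$. Then $\Hur_n$ is the cover of $\Conf_n$ with fiber $c^n$, where a generator of $B_n$ replaces two adjacent entries $(g,h)$ by $(h,h^{-1}gh)$. The tuples which generate $G$ give $\CHur_n$.

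Write $c=c_1\sqcup\dots\sqcup c_\nu$ as a union of conjugacy classes. For $\un=(n_1,\dots,n_\nu)$ with sum $n$, the space $\CHur_{\un}$ is a finite cover of the colored configuration space $\Conf_{\un}$.

Juxtaposition makes $\bigoplus_nH_*(\Hur_n,k)$ a ring. We write $[g]\in H_0(\Hur_1)$ for the class of $g\in c$. If $g^e=1$ then $[g]^e$ is central, since a block with trivial total monodromy can be braided past any other block without changing either.

\begin{theorem}[{\cite[Theorems 1.4.1, 1.4.2]{LL25}}]\label{thm:LL}
Suppose that $c$ generates $G$. There are constants $I,J>0$ with the following properties.
\begin{enumerate}[(a)]
\item If $n_\lambda>Ii+J$ and $g\in c_\lambda$, then multiplication by $[g]$ is an isomorphism from $H_i(\CHur_{\un},\Q)$ to the corresponding group with $n_\lambda$ increased by one.
\item If $n_\lambda>Ii+J$ for all $\lambda$, then $H_i(Z,\Q)\to H_i(\Conf_{\un},\Q)$ is an isomorphism for every component $Z$ of $\CHur_{\un}$.
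\end{enumerate}
\end{theorem}

For $n\ge2$, the space $\Conf_n$ has the rational homology of a circle. So for a single class and fixed $i\ge2$, part (b) gives $H_i(\CHur_n,\Q)=0$ for large $n$.

If $q$ is prime to $|G|$ and $c$ is closed under $q$-th powers, these spaces have models over $\F_q$ which are finite \'etale over $\Conf_n$ \cite[Section 2.1]{LL24}. Over $\Z[1/|G|,\zeta_{|G|}]$ they have smooth proper Deligne--Mumford compactifications with relative normal crossings boundary \cite[Corollary B.1.4]{EL23}. The Leray spectral sequence of the open immersion is therefore the same on all geometric fibers, and its $E_2$ terms are pure. It follows that the Betti numbers agree with those over $\C$, and that the number of eigenvalues of each weight in each degree is the same in all characteristics prime to $|G|$.

\subsection{Shuffle algebras}
Let $V$ have basis $(x_g)_{g\in c}$ and braiding $x_g\otimes x_h\mapsto-x_h\otimes x_{h^{-1}gh}$. It is a Yetter--Drinfeld module over $\Gamma=G\times\{\pm1\}$, where $x_g$ has degree $(g,-1)$ and $-1$ acts by $-1$. Let $\fA=\bigoplus_nV^{\otimes n}$ be its quantum shuffle algebra. This is a connected graded Hopf algebra with $\gamma(\fA)=|c|$.

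\begin{theorem}[{\cite[Theorem 1.3]{ETW17}}]\label{thm:ETW}
There are isomorphisms $H^i(\Hur_n,k)\cong\Tor^{\fA}_{n-i,n}(k,k)$. Their duals identify the product on $\bigoplus_nH_*(\Hur_n,k)$ with the Yoneda product on $\Ext_{\fA}(k,k)$.
\end{theorem}

The isomorphism identifies the bar complex with a cellular complex whose cells are labeled by words in $c$. In particular, the summand spanned by words whose letters generate $G$ computes $H^*(\CHur_n,k)$.

\subsection{Weight filtration}\label{sec:weights}
Let $T=T(V^*)$ be the tensor algebra dual to $\fA$. Ma \cite[Definition 1.6]{Ma26a} defines an increasing filtration $W$ on $T$. It satisfies $W_0T=T$ and $W_{-n}T_n=0$ for $n\ge1$, and it has the following two properties.
\begin{enumerate}[(W1)]
\item $W_vT\cdot W_wT\subseteq W_{v+w}T$.
\item A primitive element which is a sum of products from $W_vT_{>0}\cdot W_{v'}T_{>0}$, with $v+v'=w$, lies in $W_{w-1}T$.
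\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.7, Proposition 5.1]{Ma26a}}]\label{thm:Ma}
The dual filtration on $\fA$ is a filtration of Hopf algebras. Its associated graded $\fA^{gr}$ is bigraded by length $n$ and weight $w\ge0$. The number of eigenvalues of weight $2n-i-w$ on $H_c^{2n-i}(\Hur_n)$ is the dimension of the weight $w$ graded piece of $\Tor^{\fA}_{n-i,n}(k,k)$. Hence it is at most the dimension of $\Tor^{\fA^{gr}}_{n-i}(k,k)$ in bidegree $(n,w)$.
\end{theorem}

This is stated in \cite{Ma26a} for characteristic $p>|G|$. By Section \ref{sec:hurwitz} it then holds for all $p\nmid|G|$. We grade $\fA^{gr}$ by $d=n+w$, and define $\gamma=\gamma(\fA^{gr})$ for this grading.

\subsection{Modules over the bosonization}
Let $A$ and $\Lambda$ be as in Theorem \ref{thm:tor}; see \cite{HS20} for background. Then $\Lambda$ is an ordinary graded Hopf algebra with bijective antipode $S$. It is free over $A$ on either side, with $\Lambda_0=k\Gamma$ and $\Lambda_{>0}=A_{>0}\Lambda$.

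A \emph{module} will mean a graded left $\Lambda$-module $M$ which is bounded below and has finite-dimensional components. We write $h_M(x)=\sum_d\dim M_d\,x^d$, and $M\langle a\rangle$ for $M$ with all degrees raised by $a$. Complexes are indexed homologically, and $[1]$ raises the homological degree. We abbreviate
$$\Tor_j(N)=\Tor_j^A(k,N)=\Tor_j^\Lambda(\Lambda_0,N).$$
Since $\Lambda_0$ is semisimple, a bounded complex $N$ has a minimal projective resolution, whose $j$-th term is $\Lambda\otimes_{\Lambda_0}\Tor_j(N)$.

\begin{lemma}\label{lem:basic}
Let $P$ be a projective module, and let $M$ and $N$ be modules.
\begin{enumerate}[(a)]
\item The modules $P\otimes M$ and $M\otimes P$ are projective.
\item The submodule $\Lambda P_{<D}$ is a direct summand of $P$.
\item If $N$ is concentrated in degrees $\le t$ and $M$ is generated in degrees $<D$, then $N\otimes M$ is generated in degrees $<D+t$.
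\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the usual tensor identity. For (b), write $P=\Lambda\otimes_{\Lambda_0}E$, so that $\Lambda P_{<D}=\Lambda\otimes_{\Lambda_0}E_{<D}$. Part (c) follows from $n\otimes hm=h_{(2)}\left(S^{-1}(h_{(1)})n\otimes m\right)$.
\end{proof}

Let $\cO$ be the category of modules $M$ with a degree-preserving left coaction $m\mapsto m_{(-1)}\otimes m_{(0)}$ satisfying the Yetter--Drinfeld condition
\begin{equation}\label{eq:YD}
(hm)_{(-1)}\otimes(hm)_{(0)}=h_{(1)}m_{(-1)}S(h_{(3)})\otimes h_{(2)}m_{(0)} .
\end{equation}
It is a braided monoidal abelian category, with braiding $m\otimes m'\mapsto m_{(-1)}m'\otimes m_{(0)}$. So for $Y\in\cO$, the group $B_m$ acts on $Y^{\otimes m}$ by degree-preserving $\Lambda$-linear maps. We use three standard facts.
\begin{itemize}
\item By \eqref{eq:YD}, the submodule generated by a subcomodule is a subobject. As $M_{<D}$ is a subcomodule, $\Lambda M_{<D}$ is a subobject of $M$.
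\item A finite-dimensional graded vector space, with trivial action and coaction, is an object of $\cO$. Its braiding with any object, in either order, is the flip.
\item The regular module $\Lambda$ is an object of $\cO$ with coaction $h\mapsto h_{(1)}S(h_{(3)})\otimes h_{(2)}$, and the counit $\Lambda\to k$ is a morphism in $\cO$.
\end{itemize}

\section{Trivial constituents of braid representations}
In this section and the next we fix $0<x<1/\gamma(A)$, so that $x<1$ and $h_A(x)<\infty$. For a finite-dimensional representation $E$ of $B_m$, let $\triv(E)$ be the number of trivial composition factors. For a graded representation, put
$$\triv(E;x)=\sum_d\triv(E_d)\,x^d .$$
This quantity is additive in exact sequences, which the dimension of the invariants is not. Our goal is the following.

\begin{proposition}\label{prop:triv}
There is a constant $B$, depending only on $\Lambda$ and $x$, with the following property. If $Y\in\cO$ is concentrated in degrees $\ge D$ and $h_Y(x)<\infty$, then there is an integer $u$ such that
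$$\triv(Y^{\otimes m};x)\le(m+1)^u\,(Bx^D)^m\qquad\text{for all }m .$$
\end{proposition}

The obvious bound is $h_Y(x)^m$. The gain is that $B$ does not depend on $Y$.

\subsection{Composition series}
\begin{lemma}\label{lem:simple}
\begin{enumerate}[(a)]
\item There are finitely many simple objects $L_1,\dots,L_s\in\cO$ with lowest degree $0$, up to isomorphism, and $h_{L_i}(x)<\infty$ for each $i$.
\item For every $Y\in\cO$ and every integer $t$, there is a finite filtration of $Y$ in $\cO$ each of whose quotients is simple or concentrated in degrees $>t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lowest nonzero component $Y_d$ of an object $Y$ is a Yetter--Drinfeld $\Gamma$-module. If $E\subseteq Y_d$ is a simple Yetter--Drinfeld submodule, then $\Lambda E$ is a subobject with degree $d$ part $E$. Every proper subobject of $\Lambda E$ vanishes in degree $d$. So the sum $R$ of all proper subobjects is proper, and $\Lambda E/R$ is simple.

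For (b), induct on $\dim Y_{\le t}$. If this is zero there is nothing to prove. Otherwise $d\le t$, and the inductive hypothesis applies to $R$ and to $Y/\Lambda E$.

For (a), let $L$ be simple with lowest degree $0$. Then $L_0$ is simple and $L=\Lambda L_0=AL_0$, so $h_L(x)\le\dim L_0\cdot h_A(x)$. Suppose that $L'$ is another such object with $L'_0\cong L_0$. The subobject of $L\oplus L'$ generated by the diagonal copy of $L_0$ contains neither summand, as one sees in degree $0$. It therefore meets both trivially, and so it projects isomorphically onto both. Hence $L$ is determined by $L_0$. There are only finitely many simple Yetter--Drinfeld modules over a finite group.
\end{proof}

\subsection{Multiplicity spaces}
The next lemma is where characteristic zero is essential.

\begin{lemma}\label{lem:perm}
Let $E$ be a finite-dimensional representation of $B_m$, and let $\Omega$ be a finite transitive $B_m$-set. Then $\triv(E\otimes k\Omega)\le\dim E$.
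\end{lemma}
\begin{proof}
By additivity we may assume that $E$ is simple. Let $K$ be the kernel of the action on $\Omega$, a normal subgroup of finite index. By Clifford's theorem $E$ is semisimple over $K$, and hence so is $E\otimes k\Omega$. Averaging over $B_m/K$ shows that $E\otimes k\Omega$ is semisimple over $B_m$. Thus $\triv(E\otimes k\Omega)$ is the dimension of the space of equivariant maps $\Omega\to E$. Such a map is determined by its value at one point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:triv}]
Put $B=1+\sum_ih_{L_i}(x)$. Choose $t$ so large that $\sum_{d>t}\dim Y_d\,x^d\le x^D$, and filter $Y$ as in Lemma \ref{lem:simple}(b). By naturality of the braiding, the induced filtration on $Y^{\otimes m}$ is $B_m$-stable, with associated graded $(\Gr Y)^{\otimes m}$.

Let $Z$ be the direct sum of the quotients concentrated in degrees $>t$, so that $h_Z(x)\le x^D$. The other quotients are finitely many objects $L_i\langle d\rangle$ with $d\ge D$. Set
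$$M=L_1\oplus\dots\oplus L_s\oplus Z\langle-D\rangle ,$$
so that $h_M(x)\le B$. Then $\Gr Y$ is a direct summand of $M\otimes U$ for some finite-dimensional graded vector space $U$ concentrated in degrees $\ge D$. Let $u=\dim U$.

As a representation of $B_m$ we have $(M\otimes U)^{\otimes m}\cong M^{\otimes m}\otimes U^{\otimes m}$, where $B_m$ permutes the factors of $U^{\otimes m}$. Fix a homogeneous basis of $U$. The words of length $m$ in this basis fall into at most $(m+1)^u$ orbits $\Omega$, and each orbit lies in a single degree $\ge mD$. Lemma \ref{lem:perm}, applied to each component of $M^{\otimes m}$, gives
$$\triv(M^{\otimes m}\otimes k\Omega;x)\le h_M(x)^m\,x^{mD}.$$
Summing over the orbits finishes the proof.
\end{proof}

\section{Growth of Tor}
We now prove Theorem \ref{thm:tor}. A homological shift changes only the constants. So we assume that $N$ has terms $N_0,\dots,N_w$, all concentrated in internal degrees $\le t$. Fix an even integer $b>w$ and put
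$$D=\lfloor\kappa b-C_0\rfloor-t .$$

\subsection{A truncated syzygy}
Let $X\in\cO$ be the kernel of the counit $\Lambda\to k$. Splicing the exact sequences
$$0\to X^{\otimes(j+1)}\to X^{\otimes j}\otimes\Lambda\to X^{\otimes j}\to0$$
gives a resolution $P\to k$ in $\cO$. Its terms $P_j=X^{\otimes j}\otimes\Lambda$ are projective as modules.

The subobjects $P_j^-=\Lambda(P_j)_{<D}$ form a subcomplex. The quotient $Q=P/P^-$ is a complex in $\cO$, and its terms are projective as modules by Lemma \ref{lem:basic}(b). Define
$$Y=\coker(Q_{b+1}\to Q_b)\in\cO .$$
Then $Y$ is concentrated in degrees $\ge D$, and $h_Y(x)\le h_\Lambda(x)^{b+1}<\infty$. Let $\overline Q$ be the complex $Y\to Q_{b-1}\to\dots\to Q_0$. We have surjections of complexes in $\cO$
$$P\longrightarrow\overline Q\longrightarrow Y[b],$$
and we call their composite $\xi$. The next lemma says that $N$ does not see the low degrees which we have discarded.

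\begin{lemma}\label{lem:inject}
For every module $M$ and every $j\ge b+w$, the map
$$\Tor_j(N\otimes M)\cong\Tor_j(N\otimes P\otimes M)\longrightarrow\Tor_{j-b}(N\otimes Y\otimes M)$$
induced by $\xi$ is injective.
\end{lemma}
\begin{proof}
The kernel of $N\otimes\overline Q\otimes M\to N\otimes Y[b]\otimes M$ is a complex of projective modules in homological degrees $<b+w$. So this map is injective on $\Tor_j$, and it remains to treat $P\to\overline Q$.

Let $F$ be the minimal resolution of $N$, and let $\Omega=\coker(F_{b+1}\to F_b)$. By the vanishing hypothesis, $\Omega$ is concentrated in degrees $\ge\kappa b-C_0\ge D+t$. Since $b>w$, the complex $F/F_{<b}$ is a resolution of $\Omega[b]$. The complex $F_{<b}\otimes M$ consists of projective modules in homological degrees $<b$. Hence $F\otimes M\to\Omega[b]\otimes M$ is injective on $\Tor_j$.

The complex $N\otimes P$ is another projective resolution of $N$. Composing a homotopy equivalence $N\otimes P\to F$ with $F\to\Omega[b]$ gives a chain map
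$$f\colon N\otimes P\to\Omega[b]$$
such that $f\otimes M$ is injective on $\Tor_j$. It now suffices to show that $f$ factors through $N\otimes\overline Q$.

The map $f$ is nonzero only on $\bigoplus_lN_l\otimes P_{b-l}$. By Lemma \ref{lem:basic}(c), the module $N_l\otimes P^-_{b-l}$ is generated in degrees $<D+t$, where $\Omega$ vanishes. So $f$ kills it. Being a chain map, $f$ also kills the image of $N_0\otimes P_{b+1}\to N_0\otimes P_b$. These submodules span the kernel of $(N\otimes P)_b\to(N\otimes\overline Q)_b$, as required.
\end{proof}

\subsection{Braid invariance}
\begin{lemma}\label{lem:invariant}
For $m\ge1$ and $e\ge w$, there is a degree-preserving injection
$$\Tor_{mb+e}(N)\hookrightarrow\Tor_e(N\otimes Y^{\otimes m})^{B_m}.$$
\end{lemma}
\begin{proof}
The braiding of $\cO$ extends to complexes by the Koszul sign rule, and it is natural for chain maps. So both maps in
$$N\longleftarrow N\otimes P^{\otimes m}\xrightarrow{\ 1\otimes\xi^{\otimes m}\ }N\otimes Y^{\otimes m}[mb]$$
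are $B_m$-equivariant. On the left the action is trivial, because the braiding of $k$ with itself is the identity. On the right it is the usual action on $Y^{\otimes m}$, because $b$ is even. The left map is a quasi-isomorphism. We obtain a map from $\Tor_{mb+e}(N)$ to the $B_m$-invariants of $\Tor_e(N\otimes Y^{\otimes m})$.

To see that it is injective, apply $\xi$ to one factor at a time, from right to left. At each step, the unused copies of $P$ may be replaced by $k$. The step then becomes the map of Lemma \ref{lem:inject}, with $M$ a tensor power of $Y$ and $j\ge b+e$.
\end{proof}

\subsection{Proof of the growth bound}
\begin{proof}[Proof of Theorem \ref{thm:tor}]
Let $\tau_j=\sum_d\dim\Tor_{j,d}(N)\,x^d$. By the bar complex, $\Tor_e(N\otimes M)$ is a subquotient of
$$\bigoplus_lA_{>0}^{\otimes(e-l)}\otimes N_l\otimes M,$$
naturally in $M$. Taking $M=k$ shows that each $\tau_j$ is finite.

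For large $j$, write $j=mb+e$ with $w\le e<w+b$, and take $M=Y^{\otimes m}$. The invariants of a subquotient are bounded by the number of trivial composition factors. So Lemma \ref{lem:invariant} and Proposition \ref{prop:triv} give
$$\tau_j\le C_b\triv(Y^{\otimes m};x)\le C_b\,(m+1)^u\,(Bx^D)^m ,$$
where $C_b$ and $u$ do not depend on $j$. Therefore $\limsup_j\tau_j^{1/j}\le B^{1/b}x^{D/b}$. The constant $B$ does not depend on $b$, and $D/b\to\kappa$ as $b\to\infty$. Hence
$$\limsup_j\tau_j^{1/j}\le x^\kappa .$$
It follows that $\dim\Tor_{j,d}(N)\le\tau_jx^{-d}\ll(1+\epsilon)^jx^{\kappa j-d}$. Now take $x=((1+\epsilon)\gamma(A))^{-1}$. When the group is nonzero we have $0\le j\le d+C_0$, so the bound is $\ll(1+\epsilon)^{2d}\gamma(A)^{d-\kappa j}$. As $\epsilon$ is arbitrary, we are done.
\end{proof}

\section{Betti numbers and weights of Hurwitz spaces}
\subsection{The density bound}
\begin{proof}[Proof of Theorem \ref{thm:density}]
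We always have $\Tor_{j,d}(k)=0$ for $d<j$. So Theorem \ref{thm:tor} applies with $A=\fA$, $N=k$ and $\kappa=1$. Taking $(j,d)=(n-i,n)$ and using Theorem \ref{thm:ETW} gives the first bound.

For the second, we may assume that $c$ generates $G$. By Theorem \ref{thm:LL}(a) we may also assume that $n_\lambda\le Ii+J+1$ for every $\lambda$. Then $n\le|c|(Ii+J+1)$, and we apply the first bound with a smaller $\epsilon$.
\end{proof}

\subsection{Stability slopes}
In this subsection and the next, $A=\fA$. For a complex $N$, write
$$\mathcal H^i_n(N)=\Tor_{n-i,n}(N).$$
Then $\mathcal H_n^i(k)=H^i(\Hur_n,k)$, and shifts act by
\begin{equation}\label{eq:shift}
\mathcal H^i_n\left(N\langle-a\rangle[s-a]\right)=\mathcal H^{i+s}_{n+a}(N).
\end{equation}

Let $z\in H_0(\Hur_a,k)$ be invariant under conjugation by $G$, with $a>0$ even. By Theorem \ref{thm:ETW} it gives an element of $\Ext_{\fA}^{a,a}(k,k)^\Gamma=\Ext_\Lambda^{a,a}(k,k)$. Define $K(z)$ by the triangle
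$$k\langle-a\rangle[-a]\xrightarrow{\ z\ }k\longrightarrow K(z)\longrightarrow k\langle-a\rangle[1-a].$$
The first map induces the transpose $H^i(\Hur_{n+a})\to H^i(\Hur_n)$ of stabilization by $z$. We can represent $K(z)$ by a bounded complex of finite-dimensional modules: take any bounded representative, and divide by its part in large internal degrees, which is acyclic.

\begin{definition}\label{def:slope}
A number $\sigma\in(0,1)$ is a \emph{stability slope} for $(G,c)$ if there are classes $z_1,\dots,z_r$ as above and a constant $C$ such that $K=K(z_1)\otimes\dots\otimes K(z_r)$ satisfies
$$\mathcal H^i_n(K)=0\qquad\text{for }i<\sigma n-C .$$
\end{definition}

This is the Hopf-algebraic form of the iterated quotients used in \cite{LL25,Ma26c}.

\begin{example}\label{eg:nonsplit}
Let $(G,c)$ be non-splitting. By \cite{EVW16}, multiplication by a suitable class $U=\sum_{g\in c}[g]^e$ is eventually bijective in each homological degree. By Theorem \ref{thm:LL}(b), applied to the subgroups of $G$, the stable homology vanishes for $i\ge2$. So homological stability of slope $\sigma$ in the usual sense gives $H_i(\Hur_n,\Q)=0$ for $2\le i<\sigma n-O(1)$. Then $\sigma$ is a stability slope, with $r=1$ and $z_1=U^2$.
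\end{example}

\begin{lemma}\label{lem:exists}
Every pair $(G,c)$ has a stability slope.
\end{lemma}
\begin{proof}
The classes $y_g=[g]^{2|G|}$ are central. So $M_i=\bigoplus_nH_i(\Hur_n,k)$ is a module over the polynomial ring $R=k[y_g:g\in c]$. Let $z_1,\dots,z_r$ be the elementary symmetric polynomials in the $y_g$.

The defining triangles filter $K$ by shifts of $k$. The first page of the resulting spectral sequence is dual to the Koszul complex of $z_1,\dots,z_r$ on $\bigoplus_iM_i$. It therefore suffices to show that the Koszul homology of $M_i$ lies in degrees $n=O(i+1)$.

Filtering by monodromy group, we may replace $M_i$ by $M=\bigoplus_nH_i(\CHur_n^{G',c\cap G'},k)$ for a subgroup $G'$. Choose one element $g_\lambda$ in each $G'$-class in $c\cap G'$. By Theorem \ref{thm:LL}(a), the Koszul complex of the $y_{g_\lambda}$ on $M$ is acyclic in any multidegree with some $n_\lambda>Ii+J+2|G|$. So $M$ is finitely generated, and this Koszul homology lies in degrees $O(i+1)$.

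Finally, let $f$ be any homogeneous sequence in $R_{>0}$ with $M/fM$ finite-dimensional. The top degree of the Koszul homology of $f$ differs from the top degree of the local cohomology $H^*_{R_{>0}}(M)$ by at most the sum of the degrees in $f$. Indeed, the Koszul homology is unchanged on replacing $M$ by its local cohomology complex, and that complex is a colimit of extensions of downward shifts of the Koszul complex. Applying this to both $(y_{g_\lambda})$ and $(z_l)$ proves the claim.
\end{proof}

\subsection{Growth from the stability line}
\begin{proof}[Proof of Theorem \ref{thm:slope}]
Let $z_1,\dots,z_r$ and $K$ be as in Definition \ref{def:slope}, and let $a_l$ be the degree of $z_l$. Theorem \ref{thm:tor} applies to $K$ with $\kappa=1/(1-\sigma)$. Since $n-\kappa(n-i)=(i-\sigma n)/(1-\sigma)$, it gives
\begin{equation}\label{eq:Kbound}
\dim\mathcal H_n^i(K)\ll(1+\epsilon)^n|c|^{\frac{i-\sigma n}{1-\sigma}} .
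\end{equation}
We claim that for $i\ge2$,
\begin{equation}\label{eq:compare}
\dim H^i(\CHur_n,k)\le\sum_{s_1,\dots,s_r\ge0}\dim\mathcal H^i_{n+s_1a_1+\dots+s_ra_r}(K).
\end{equation}

For a proper subgroup $G'$, the words in $c\cap G'$ span a subalgebra $\fA_{G'}\subseteq\fA$. Divide the bar complex of $\fA$ with coefficients in $N$ by the sum of the bar complexes of the $\fA_{G'}$. Write $\mathcal C_n^i(N)$ for the homology of the quotient in bidegree $(n-i,n)$. The quotient complex is exact in $N$, so $\mathcal C$ sends triangles to long exact sequences, and it satisfies \eqref{eq:shift}. There is a natural map $\mathcal H\to\mathcal C$. For $N=k$ it is the surjection $H^i(\Hur_n)\to H^i(\CHur_n)$.

Let $K_t=K(z_1^t)\otimes\dots\otimes K(z_r^t)$. The cone of $k\to K_t$ is an iterated extension of the objects
$$k\langle-ta_\Sigma\rangle\left[\,|\Sigma|-ta_\Sigma\right],\qquad\emptyset\ne\Sigma\subseteq\{1,\dots,r\},\qquad a_\Sigma=\sum_{l\in\Sigma}a_l .$$
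By \eqref{eq:shift}, the functor $\mathcal C_n^{i-1}$ sends these to $H^{i-1+|\Sigma|}(\CHur_{n+ta_\Sigma})$. The cohomological degree here is at least $2$, so these groups vanish for large $t$ by Theorem \ref{thm:LL}(b). For such $t$, the map $\mathcal C_n^i(k)\to\mathcal C_n^i(K_t)$ is injective. The composite
$$\mathcal H_n^i(k)\twoheadrightarrow\mathcal C_n^i(k)\hookrightarrow\mathcal C_n^i(K_t)$$
factors through $\mathcal H_n^i(K_t)$, and hence $\dim H^i(\CHur_n)\le\dim\mathcal H_n^i(K_t)$.

By the octahedral axiom, $K(z_l^t)$ is an iterated extension of the objects $K(z_l)\langle-sa_l\rangle[-sa_l]$ with $0\le s<t$. Taking the tensor product over $l$ and using \eqref{eq:shift} proves \eqref{eq:compare}.

We may assume that $i\le n$. A term $\mathcal H^i_{n'}(K)$ in \eqref{eq:compare} vanishes unless $n\le n'\le(i+C)/\sigma$. So there are $O(n^r)$ nonzero terms. Each satisfies the required bound by \eqref{eq:Kbound}, after decreasing $\epsilon$.
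\end{proof}

\subsection{Weights}
\begin{proof}[Proof of Theorem \ref{thm:weights}]
Apply Theorem \ref{thm:tor} to $A=\fA^{gr}$, with $N=k$ and $\kappa=1$. The group $\Tor_{n-i}$ in bidegree $(n,w)$ has $d=n+w\le2n$ and $d-j=i+w$. So its dimension is $\ll(1+\epsilon)^{2n}\gamma^{i+w}$. Summing over $i+w=u$ and using Theorem \ref{thm:Ma} gives the first assertion. Since $w\ge0$, we have $\gamma\le|c|$.

For the last inequality, let $x^{-1}=4\max(\Delta+1,\sqrt{|c|})$. We must show that
\begin{equation}\label{eq:converge}
\sum_{n,w}\dim\left(\Gr^W_{-w}T_n\right)x^{n+w}<\infty .
\end{equation}

Call a nonempty sequence $p=(g_1,\dots,g_m)$ of pairwise commuting elements of $c$ a \emph{cluster}, and write $|p|=m$. On the generators of $T$ indexed by pairwise commuting elements, the braiding is minus the flip. So the Lie superalgebra that they generate, with all generators odd, consists of primitive elements. Let $b_p\in T_m$ be the left-normed superbracket attached to $p$. By (W2) and induction, $b_p\in W_{1-|p|}T$.

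Let $F_{-w}T$ be the span of the products $b_{p_1}\cdots b_{p_s}$ with $\sum_l(|p_l|-1)\ge w$. Then $F_0T=T$, and $F_{-w}T\subseteq W_{-w}T$ by (W1). Since $x<1$, it suffices to prove \eqref{eq:converge} with $F$ in place of $W$.

Say that two clusters \emph{conflict} if they are equal, or if some entry of one fails to commute with some entry of the other. If $p$ and $p'$ do not conflict, then $[b_p,b_{p'}]$ is a linear combination of brackets $b_{p''}$ with $|p''|=|p|+|p'|$. So $b_p$ and $b_{p'}$ commute up to sign in $\Gr^FT$. Therefore $\Gr^FT$ is spanned by elements indexed by \emph{heaps}, that is, by words in clusters modulo the commutation of non-conflicting clusters. Give a cluster the mass $v(p)=x^{2|p|-1}$, and a heap the product of the masses of its pieces. It suffices to show that the heaps have finite total mass.

A heap is partially ordered by the order in which conflicting pieces occur. Call it a \emph{pyramid} if it has a unique maximal piece, its top. The maximal pieces of a heap are distinct clusters. Removing the pieces below each of them in turn writes the heap as a product of pyramids with these tops. Let $\Pi_s(p)$ be the total mass of the pyramids with top $p$ and at most $s$ pieces. Removing the top gives
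$$\Pi_{s+1}(p)\le v(p)\prod_{p'\text{ conflicts with }p}\left(1+\Pi_s(p')\right).$$
Apart from $p$ itself, at most $m|p|\Delta|c|^{m-1}$ clusters of length $m$ conflict with $p$. Writing $\mathrm e=\exp(1)$, we get
$$\sum_{p'\text{ conflicts with }p}v(p')\,\mathrm e^{|p'|}\le \mathrm ex+\frac{|p|\,\Delta\,\mathrm ex}{(1-\mathrm e|c|x^2)^2}\le|p|\,\frac{\mathrm e/4}{(1-\mathrm e/16)^2}<|p| .$$
By induction on $s$, it follows that $\Pi_s(p)\le v(p)\mathrm e^{|p|}$. So the total mass of all heaps is at most $\exp\left(\sum_pv(p)\mathrm e^{|p|}\right)$. This is finite because $\mathrm e|c|x^2<1$.
\end{proof}

\section{Consequences of the density theorem}
We use throughout Deligne's bound that the eigenvalues on $H_c^{2n-i}$ have absolute value at most $q^{n-i/2}$.

\subsection{One conjugacy class}
\begin{proof}[Proof of Theorem \ref{thm:count}]
The cohomology of $\CHur_n/G$ is the $G$-invariant part of that of $\CHur_n$, so our bounds apply to both choices of $X_n$. For large $n$, Theorem \ref{thm:LL}(b) shows that each component has the same $H^0$ and $H^1$ as $\Conf_n$. These two degrees contribute $N_n(q^n-q^{n-1})$ to the trace formula. By \eqref{eq:compare}, the remaining cohomology lies in degrees $\sigma n-C\le i\le n$.

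Theorem \ref{thm:slope} now gives
$$E_n\ll(1+\epsilon)^n\sum_{\sigma n-C\le i\le n}|c|^{\frac{i-\sigma n}{1-\sigma}}\,q^{n-i/2}.$$
The summands form a geometric progression in $i$, so the largest is at an endpoint. The endpoint values are $O(q^{(1-\sigma/2)n})$ and $|c|^nq^{n/2}$. This proves (a).

For (b), every remaining eigenvalue has weight $2n-u$ with $u\ge\sigma n-C$. By Theorem \ref{thm:weights},
$$E_n\ll(1+\epsilon)^nq^n\sum_{u\ge\sigma n-C}\left(\gamma/\sqrt q\right)^u .$$
If $q>\gamma^2$, this is a power saving for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CL}]
Take $G=H\rtimes\Z/2\Z$, with $c$ the class of involutions. This class is non-splitting and $|c|=|H|$. By \cite[Section 8]{EVW16}, the average in question is $\#X_n(\F_q)/(q^n-q^{n-1})$ for $X_n=\CHur_n/G$, and $N_n=1$ for large odd $n$. By \cite[Corollary 1.6 and the proof of Theorem 1.7]{Ma26c}, these spaces are homologically stable with slope $1/(2r+3)$. Now apply Example \ref{eg:nonsplit} and Theorem \ref{thm:count}(a).
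\end{proof}

\subsection{Several conjugacy classes}
Frobenius permutes the classes $c_\lambda$ through $q$-th powering. If $\un$ is invariant under this permutation, then $\CHur_{\un}$ and $\Conf_{\un}$ have compatible models over $\F_q$.

\begin{proposition}\label{prop:components}
Suppose that $c$ generates $G$ and $q>|c|^2$. There is $\eta>0$ such that, for every invariant $\un$ and every geometric component $Z$ of $\CHur_{\un}$ fixed by Frobenius,
$$\#Z(\F_q)=\#\Conf_{\un}(\F_q)+O\left(q^{\,n-\eta\min_\lambda n_\lambda}\right).$$
Moreover, the stack $[\CHur_{\un}/G]$ has $O(q^n)$ points over $\F_q$. Both estimates are uniform in $\un$.
\end{proposition}
\begin{proof}
Choose $\epsilon$ with $\theta=(|c|+\epsilon)/\sqrt q<1$. By Theorem \ref{thm:density}, degree $i$ contributes $O(q^n\theta^i)$ to the trace formula for $Z$ or for $[\CHur_{\un}/G]$. Summing over $i$ gives the second assertion.

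For the first, the cohomology of $\Conf_{\un}$ is a Frobenius-stable direct summand of that of its finite \'etale cover $Z$. By Theorem \ref{thm:LL}(b), the complement lies in degrees $i\ge(\min_\lambda n_\lambda-J)/I$. Summing $q^n\theta^i$ over these degrees gives the error term.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:malle}]
Take $c=G\setminus\{1\}$. Up to bounded multiplicity, the extensions being counted are the $\F_q$-points of the stacks $[\CHur_{\un}/G]$ for invariant $\un$. All ramification is tame. So the discriminant is $q^{f(\un)}$ with $f(\un)=\sum_\lambda\ind(c_\lambda)n_\lambda$, up to a bounded factor from the place at infinity. The upper bound follows from Proposition \ref{prop:components} and the elementary estimate
\begin{equation}\label{eq:lattice}
\sum_{\substack{\un\text{ invariant}\\ q^{f(\un)}\le X}}q^{n}\asymp X^{1/a}(\log X)^{b-1}.
\end{equation}

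For the lower bound we use the description of components by lifting invariants \cite[Section 12]{LWZB24}. It provides an integer $m_0$ such that $\CHur_{\un}$ has a component fixed by Frobenius whenever $\un$ is invariant and all $n_\lambda$ are large multiples of $m_0$. By the usual squarefree sieve, $q^{-n}\#\Conf_{\un}(\F_q)$ tends to a positive Euler product as $\min_\lambda n_\lambda\to\infty$. Proposition \ref{prop:components} therefore gives $\#\CHur_{\un}(\F_q)\gg q^n$ for these $\un$, once $\min_\lambda n_\lambda$ exceeds a fixed constant. Restricting the sum in \eqref{eq:lattice} to such $\un$ does not change its order of magnitude.
\end{proof}

\end{document}
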